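# Preduals of $H^\infty$ in several variables: uniqueness for the ball and the polydisc, and a counterexample in $\mathbb C^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $H^\infty(\Omega)$ has a strongly unique isometric predual when $\Omega\subset\mathbb C^n$ is the ball, the polydisc, or any bounded domain with $C^2$ boundary. In contrast, for every $n\ge2$ there is a bounded pseudoconvex domain in $\mathbb C^n$ whose $H^\infty$ has two non-isomorphic isometric preduals. The counterexample comes from a realization theorem: for every separable Banach space $X$, the algebra $H^\infty(\mathbb D^2\times B_X)$ is isometrically isomorphic to $H^\infty$ of a bounded pseudoconvex domain in $\mathbb C^2$.

## 1. Introduction

Banach spaces are complex, $B_X$ is the open unit ball of $X$, and $\mathbb D=B_{\mathbb C}$. A domain is a nonempty connected open set. We write $H^\infty_1(V)$ for the closed unit ball of the algebra $H^\infty(V)$ of bounded holomorphic functions on $V$.

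A *predual* of a Banach space $A$ is a closed subspace $E\subset A^*$ for which the natural map $A\to E^*$ is a surjective isometry. Every Banach space whose dual is isometric to $A$ is isometric to such an $E$. If there is exactly one such subspace, $A$ has a *strongly unique predual*. For an open subset $V$ of a Banach space, the closed span $G^\infty(V)$ of the point evaluations $\delta_z$ is a predual of $H^\infty(V)$ [Mu].

### Previous results

Ando [An] and Wojtaszczyk [Wo] proved that $H^\infty(\mathbb D)$ has a unique predual. This was extended to certain abstract function algebras by Chaumat [Ch], to finite subdiagonal algebras by Ueda [Ue], and to finitely connected planar domains by Ravichandran and Yavuz [RY].

In several variables, uniqueness was known for operator-theoretic analogues of $H^\infty$. These include free semigroup algebras (Davidson and Wright [DW]) and the multiplier algebra of the Drury–Arveson space (Kennedy and Yang [KY]).

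For $H^\infty$ itself the problem remained open. Clouâtre and Davidson [CD, §1] record it for the Euclidean ball in dimension greater than one. García-Sánchez, de Hevia and Tradacete [GHT, §3.1] record it for polydiscs, and ask whether $H^\infty(V)$ has a unique isometric predual for every open subset $V$ of a Banach space. The parallel question for Lipschitz functions was recently answered positively by Aliaga, Cúth and Vico [ACV].

### New results

We answer the questions for the ball and the polydisc positively, and the general question negatively.

**Theorem A.** *The space $H^\infty(\Omega)$ has a strongly unique predual when $\Omega$ is:*

1. *a domain in $\mathbb C$;*
2. *a bounded domain in $\mathbb C^n$ with $C^2$ boundary, not necessarily pseudoconvex;*
3. *a finite product of domains as in (1) and (2);*
4. *the open unit ball of $\ell^2$.*

We claim no novelty for (1), which is included for use in (3) and for comparison with the next theorem.

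**Theorem B.** *For every $n\ge2$ there is a bounded pseudoconvex domain $\Omega\subset\mathbb C^n$ such that $H^\infty(\Omega)$ has both a separable and a nonseparable predual.*

Thus uniqueness holds for all domains in $\mathbb C^n$ exactly when $n=1$. Theorem B rests on the following result.

**Theorem C.** *Let $X$ be a separable Banach space and $n\ge2$. There are a pseudoconvex domain $\Omega\subset\mathbb D^n$ and a holomorphic map $\gamma:\Omega\to B_X$ such that*
$$F\longmapsto F(z,\gamma(z))$$
*is an isometric algebra isomorphism of $H^\infty(\mathbb D^n\times B_X)$ onto $H^\infty(\Omega)$.*

Sibony [Si] constructed a bounded pseudoconvex domain whose bounded holomorphic functions all extend to a larger domain of the same dimension. In Theorem C they extend uniquely to a domain of higher, possibly infinite, dimension.

We do not characterize the domains with a unique predual. In particular, we do not settle the case of arbitrary nonsmooth convex domains in $\mathbb C^n$.

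### Method

Our proof of Theorem A resembles Hay's extension [Ha, §2] of lemmas of Glicksberg [Gl]. Working in a containing $C^*$-algebra, Hay combines invariance of an annihilator under multiplication with a norm-controlled decomposition. This shows that a sum of subspaces is weak\* closed, and Hahn–Banach identifies the sum.

We work with an *unknown* weak\* topology on $H^\infty(\Omega)$. The containing $C^*$-algebra gives invariance under multiplication, and a solution of Gleason's division problem at one point gives the decomposition. Theorem C is proved by a separate construction with rational maps.

## 2. Uniqueness

Let $A=H^\infty(\Omega)$, let $E$ be any predual of $A$, and put $\tau=\sigma(A,E)$. By Hahn–Banach:
$$\text{if }S\subset E\text{ separates the points of }A,\text{ then }E=\overline{\operatorname{span}}\,S.\tag{2.1}$$

### 2.1. A criterion

The first lemma is a case of the automatic weak\* continuity of multipliers, due to Blecher and Magajna [BM]. We include a direct proof.

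**Lemma 1.** *If a bounded net $(f_i)_{i\in I}$ converges to $f$ in $\tau$, then $gf_i\to gf$ in $\tau$ for every $g\in A$.*

*Proof.* We may assume $f=0$. By compactness, it suffices to show that every $\tau$-cluster point $h$ of $(gf_i)$ is zero. Choose an ultrafilter on $I$, containing all tails, along which $gf_i\to h$. Taking $\tau$-limits along it defines a linear contraction $P:\ell^\infty(I,A)\to A$ that sends each constant family to its value.

Regard $A$ as a uniform algebra in the $C^*$-algebra $C(K)$ that it generates. Let $x$ belong to the Choquet boundary, so that $\delta_x$ is the only probability measure on $K$ representing evaluation at $x$ on $A$. The unital norm-one functional $\delta_x\circ P$ extends to a state $s$ of $\ell^\infty(I,C(K))$.

The restriction of $s$ to the constant families is a representing measure for $x$. Hence $s(|g-g(x)|^2)=0$. By Cauchy–Schwarz,
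$$h(x)=s\big((gf_i)_i\big)=g(x)\,s\big((f_i)_i\big)=0.$$
The Choquet boundary is norming for $A$, so $h=0$. ∎

**Lemma 2.** *If $J=g_1A+\dots+g_kA$ has finite codimension in $A$, then every linear functional vanishing on $J$ belongs to $E$.*

*Proof.* The ideal $J$ is the range of a bounded operator $A^k\to A$ and has finite codimension, so it is norm closed. By the open mapping theorem, there is $C$ such that each $f\in J$ can be written as $\sum g_jh_j$ with $\|h_j\|\le C\|f\|$.

Suppose a net in the unit ball of $J$ converges to $f$ in $\tau$. Decompose its terms in this way, and pass to a subnet along which all $k$ coefficients converge in $\tau$. Lemma 1 gives $f\in J$. By the Krein–Šmulian theorem, $J$ is $\tau$-closed. The quotient $A/J$ is then finite-dimensional and Hausdorff, so every functional on it is continuous. ∎

**Proposition 3.** *Let $\Omega\subset\mathbb C^n$ be a domain. Suppose $g_1,\dots,g_k\in A$ have a common zero $a\in\Omega$ and generate an ideal $J$ of finite codimension. Then $A$ has a strongly unique predual.*

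*Proof.* Each power $J^m$ is finitely generated. Thus $J^m/J^{m+1}$ is a finitely generated module over the finite-dimensional algebra $A/J$, and every $J^m$ has finite codimension.

The functional $f\mapsto\partial^\alpha f(a)$ vanishes on $J^{|\alpha|+1}$, so it belongs to $E$ by Lemma 2. These functionals separate the points of $A$, since $\Omega$ is connected. By (2.1), $E$ is their closed span, which does not depend on $E$. ∎

### 2.2. Proof of Theorem A(1)–(3)

Say that $\Omega$ has *property (G)* if there are $a\in\Omega$, finitely many $g_j\in A$ vanishing at $a$, and bounded linear operators $T_j$ on $A$ such that
$$f-f(a)=\sum_jg_j\,T_jf\qquad(f\in A).$$
By Proposition 3, it suffices to verify (G).

**Planar domains.** The case $A=\mathbb C$ is trivial. Otherwise fix $a\in\Omega$ and a nonconstant $h\in A$, and let $m$ be the order of the zero of $h-h(a)$ at $a$. Let $u$ be the scalar multiple of $(h-h(a))/(z-a)^m$ with $u(a)=1$. Both $u$ and $(z-a)u$ are bounded, and
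$$f-f(a)=(1-u)\,(f-f(a))+(z-a)u\cdot\frac{f-f(a)}{z-a}.$$

**Products.** Suppose $\Omega_1$ and $\Omega_2$ have (G) at $a$ and $b$. For $f\in H^\infty(\Omega_1\times\Omega_2)$, the map $w\mapsto f(\cdot,w)$ is bounded and holomorphic with values in $H^\infty(\Omega_1)$. Applying the operators for $\Omega_1$ to this map decomposes $f(z,w)-f(a,w)$. The operators for $\Omega_2$ decompose $f(a,w)-f(a,b)$. So the product has (G).

**Bounded convex domains with $C^2$ boundary.** Here (G) holds at every point $a$, with $g_j=z_j-a_j$. This is Leibenzon's theorem (see [Ru, §6.6]), whose proof we recall.

Take $a=0$ and set $T_jf(z)=\int_0^1\partial_jf(tz)\,dt$, so that $\sum z_jT_jf=f-f(0)$. Let $\zeta$ be a boundary point and $v$ a unit complex tangent vector at $\zeta$. Taylor's formula for the Minkowski functional gives $c>0$, independent of $\zeta$ and $v$, such that $t\zeta+\lambda v$ lies in the domain whenever $0\le t<1$ and $|\lambda|<c\sqrt{1-t}$.

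For $z=s\zeta$ with $\frac12\le s<1$, Cauchy's estimate and the identity above give
$$\Big|\sum v_jT_jf(z)\Big|\le\frac{2\|f\|}{c},\qquad \Big|\sum\zeta_jT_jf(z)\Big|\le4\|f\|.$$
The vector $\zeta$ is uniformly transverse to the complex tangent space. These estimates and the maximum principle therefore bound each $T_j$.

**General bounded domains with $C^2$ boundary.** We first enclose $\Omega$ in a strongly convex domain that agrees with it near one boundary point.

Take a point of $\overline\Omega$ farthest from the origin. After a translation and a unitary map, this point is $0$ and
$$\Omega\subset\{t>c|y|^2\}$$
for some $c>0$. Here $t=\operatorname{Re}z_1$, and $y$ denotes the other real coordinates. In a neighbourhood $\mathcal N$ of $0$ we have $\Omega=\{t>h(y)\}$, where $h$ is $C^2$, $h(0)=0$, $dh(0)=0$, and $h\ge c|y|^2$. In particular, $\operatorname{Hess}h\ge cI$ near $0$. Fix $t_0>0$ with $\{c|y|^2<t<t_0\}\subset\mathcal N$.

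Let $\chi_0:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For large $N$ put
$$\chi(y)=\chi_0\big(N^{-1}\log(1/|y|)\big),\qquad H=c|y|^2+\chi\cdot(h-c|y|^2),$$
with $\chi(0)=1$. Since $|y||\nabla\chi|+|y|^2|\nabla^2\chi|=O(1/N)$, we have
$$\operatorname{Hess}H=2c(1-\chi)I+\chi\operatorname{Hess}h+O(1/N).$$
Fix $N$ so large that $\operatorname{Hess}H\ge(c/2)I$ everywhere and $h<t_0$ on $\operatorname{supp}\chi$.

Then $t>H(y)$ on $\Omega$. This is clear if $y\notin\operatorname{supp}\chi$. Otherwise $t>h(y)\ge H(y)$, by the local description when $t<t_0$ and by the choice of $N$ when $t\ge t_0$.

Take $T>\sup_\Omega t$ and set
$$\Omega'=\{H(y)-t+\max(t-T,0)^3<0\}.$$
This is a bounded convex domain with $C^2$ boundary containing $\Omega$. It is strongly convex. Indeed, the defining function has positive definite Hessian where $t>T$, and where $t\le T$ every nonzero tangent vector has a nonzero $y$-component. Moreover, for small $t_1>0$,
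$$\Omega'\cap\{t<t_1\}=\Omega\cap\{t<t_1\}.$$

We use the classical uniform estimate for $\bar\partial$ on bounded strongly pseudoconvex domains with $C^2$ boundary [Øv, HL]. It gives a linear operator $S$ on the bounded smooth $\bar\partial$-closed $(0,1)$-forms on $\Omega'$ such that $\bar\partial S\alpha=\alpha$ and $\|S\alpha\|_\infty\le C\|\alpha\|_\infty$.

Choose $a\in\Omega$ with $\operatorname{Re}a_1<t_1/3$. Let $\kappa(t)$ be smooth, equal to $1$ for $t\le t_1/2$ and to $0$ for $t\ge3t_1/4$. For $f\in A$, the form $\alpha=f\,\bar\partial\kappa/(z_1-a_1)$, extended by zero, is bounded, smooth and $\bar\partial$-closed on $\Omega'$. Hence
$$F=\kappa f-(z_1-a_1)S\alpha\in H^\infty(\Omega'),\qquad g=\frac{(1-\kappa)f}{z_1-a_1}+S\alpha\in H^\infty(\Omega).$$
Both functions depend linearly and boundedly on $f$. Also $f=F+(z_1-a_1)g$ on $\Omega$, and $F(a)=f(a)$. Applying Leibenzon's decomposition to $F$ proves (G) for $\Omega$. ∎

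### 2.3. Proof of Theorem A(4)

Let $\Omega=B_{\ell^2}$ and $M=\{f\in H^\infty_1(\Omega):f(0)=0\}$. For $f\in M$ put $h_j(z)=\int_0^1\partial_jf(tz)\,dt$, so that $f=\sum z_jh_j$. The Schwarz lemma gives $|\sum z_jh_j(z)|\le\|z\|$. For a unit vector $v\perp z$, Cauchy's estimate gives
$$\Big|\sum v_jh_j(z)\Big|\le\int_0^1(1-t^2)^{-1/2}dt=\frac\pi2.$$
Thus $\sum|h_j|^2\le1+\pi^2/4\le4$. Consequently, for every $N$,
$$\sum_{j\le N}|h_j|^2\le4,\qquad \frac14\Big|f-\sum_{j\le N}z_jh_j\Big|^2+\sum_{j\le N}|z_j|^2\le1\quad\text{on }\Omega.\tag{2.2}$$

A finite inequality $\sum|u_k|^2\le1$ in $A$ passes to $\tau$-limits, because it says that $\|\sum c_ku_k\|\le1$ for all unit vectors $(c_k)$. Let $f$ be a $\tau$-limit of a net in $M$, and pass to a subnet along which all the coefficients converge. By Lemma 1, their limits $h_j\in A$ satisfy (2.2).

It follows that $d=f-\sum z_jh_j$ is holomorphic and $|d(z)|^2\le4(1-\|z\|^2)$. The maximum principle on a complex line through $0$ gives $f(0)=d(0)=0$. So $M$ is $\tau$-closed, and $\delta_0\in E$ by Krein–Šmulian.

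Thus $\delta_0$ belongs to every predual. The automorphisms of $\Omega$ act transitively and induce surjective isometries of $A$, whose adjoints permute the preduals. Hence every $\delta_z$ belongs to $E$, and $E=G^\infty(\Omega)$ by (2.1). ∎

## 3. Proof of Theorem C

It suffices to treat $n=2$. The general case follows by taking the product with $\mathbb D^{n-2}$, since $H^\infty(V\times\mathbb D^k)=H^\infty(\mathbb D^k,H^\infty(V))$.

Give $\mathbb C^2\times X$ the norm $\max(|z_1|,|z_2|,\|x\|)$. Its open unit ball is $U=\mathbb D^2\times B_X$. Let $\pi$ be the projection onto $\mathbb C^2$. All lines below are complex affine lines.

A *stage* is a pair $(D,\gamma)$, where $D\Subset\mathbb D^2$ is a domain and $\gamma=P/R$. Here $P$ is a polynomial on $\mathbb C^2$ with coefficients in $X$, $R$ is a scalar polynomial without zeros on $\overline D$, and $\|\gamma\|<1$ on $\overline D$. We write $\Gamma(z)=(z,\gamma(z))$, and use the same convention for $\gamma'$ and $\gamma_m$.

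**Proposition 4.** *Let $(D,\gamma)$ be a stage, $L\subset D$ compact, $Y\subset U$ finite, and $\varepsilon>0$. There is a stage $(D',\gamma')$, with $D'$ pseudoconvex and $\overline D\subset D'$, such that:*

* *(a) $\|\gamma'-\gamma\|<\varepsilon$ on $\overline D$;*
* *(b) for each $f\in H^\infty_1(D')$ there is $F\in H^\infty_1(U)$ with $\max_L|f-F\circ\Gamma|<\varepsilon$;*
* *(c) $|F(y)|\le\sup_{D'}|F\circ\Gamma'|+\varepsilon$ for all $y\in Y$ and $F\in H^\infty_1(U)$.*

We will make the graph of $\gamma'$ contain, up to finitely many points, a large network of crossing lines. In the limit, bounded holomorphic functions on this network extend to $U$.

### Step 1. Initial lines

Let $r=\max_{\overline D}\|z\|<1$, and put
$$K=r\overline{\mathbb D}^2,\qquad W=(\mathbb D^2\setminus K)\times B_X.$$
Choose a Euclidean ball $\Delta\subset\mathbb D^2$, centred at a point of $\overline D$ of norm $r$, on which $R\ne0$ and $\|\gamma\|<1$. It meets $D$ and contains a point $b\notin K$.

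There are points $a_1,\dots,a_k\in\Delta\cap D$, with $k\ge1$, such that
$$h\in H^\infty(D),\quad\|h\|\le2,\quad h(a_1)=\dots=h(a_k)=0\quad\Longrightarrow\quad\max_L|h|<\varepsilon.\tag{3.1}$$
Indeed, by Montel's theorem and the identity theorem, a long enough initial segment of a dense sequence in $\Delta\cap D$ has this property.

Let $\ell_1,\dots,\ell_s$ be the distinct lines joining $b$ to the points $a_j$. For $i\le s$, put $\varphi_i=\gamma|_{\ell_i}$ and $O_i=\ell_i\cap\Delta$. Let $\Sigma_i\subset U$ be the graph of $\varphi_i$ over the disc $O_i$.

### Step 2. Adding one line

Call a line $\Lambda\subset\mathbb C^2\times X$ *admissible* if $\pi(\Lambda)$ is a line disjoint from $K$. Call a pair of distinct points admissible if the line through them is admissible. Since $K$ is compact, admissibility is an open condition. Every point of $W$ lies on an admissible line, for instance one parallel to a coordinate axis of $\mathbb C^2$.

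We will choose admissible lines $\Lambda_i$ for $i>s$. Each is the graph of an affine map $\varphi_i$ over $\ell_i=\pi(\Lambda_i)$. For these indices put
$$\Sigma_i=\Lambda_i\cap U\subset W,\qquad O_i=\pi(\Sigma_i).$$

For $m\ge s$ we will also construct rational maps $\gamma_m=P_m/R_m$ and increasing finite sets $N_m\subset\ell_1\cup\dots\cup\ell_m$ of *marked points*. We start with $P_s=P$, $R_s=R$ and $N_s=\emptyset$, and maintain the following conditions.

* (I1) The lines $\ell_1,\dots,\ell_m$ are distinct. The polynomial $R_m$ has only finitely many zeros on each of them, and none on $\overline D\cup N_m$.
* (I2) $\gamma_m=\varphi_i$ on $\ell_i\setminus\{R_m=0\}$ for $i\le m$.
* (I3) $\max_{\overline D}\|\gamma_m-\gamma\|<\min\big(\varepsilon,\,1-\max_{\overline D}\|\gamma\|\big)$.

Suppose these hold for $m$. Let $\Lambda$ be an admissible line, the graph of $\varphi$ over $\ell$, and let $J\subset\pi(\Lambda\cap U)$ be finite and nonempty. Assume:

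* (α) $\ell$ differs from $\ell_1,\dots,\ell_m$ and misses $N_m$.
* (β) Each $z\in J$ satisfies $R_m(z)\ne0$. Either $z$ lies on none of $\ell_1,\dots,\ell_m$, or it lies on exactly one of them and $\varphi(z)=\gamma_m(z)$.

We show that the construction can continue with $\Lambda_{m+1}=\Lambda$ and $N_{m+1}=N_m\cup J$.

Let $\lambda=0$ be an affine equation for $\ell$, and let $Q$ be the product of affine equations for $\ell_1,\dots,\ell_m$. Consider the one-variable rational map
$$\psi=\frac{\varphi-\gamma_m}{Q}\Big|_\ell.$$
It has no pole in $J$: by (β), any zero of $Q|_\ell$ in $J$ is simple and is also a zero of the numerator. Write $\psi=(p/q)|_\ell$, where $p$ is an $X$-valued polynomial on $\mathbb C^2$ and $q$ is a scalar polynomial without zeros in $J$. For large $M>0$, define
$$\gamma_{m+1}=\gamma_m+\frac{Qp}{q+M\lambda},\qquad R_{m+1}=R_m\,(q+M\lambda).$$

Since $\lambda$ has no zero on the compact set $\overline D\cup N_m$, neither does $q+M\lambda$ for large $M$. For the same reason the correction tends to zero uniformly on $\overline D$ as $M\to\infty$.

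On each old line, $q+M\lambda$ vanishes identically for at most one value of $M$, and the correction is zero because $Q=0$. On $\ell$ we have $q+M\lambda=q$, so $\gamma_{m+1}=\varphi$ there and $R_{m+1}$ has no zero in $J$. Thus (I1)–(I3) hold for $m+1$ when $M$ is large.

### Step 3. The network

Fix a countable base of nonempty open subsets of $W$. We perform two kinds of tasks.

*Density task for a basic set $B$.* Choose $x\in B$ such that $\pi x$ lies on no existing line and $R_m(\pi x)\ne0$. Choose an admissible line through $x$ whose projection misses $N_m$; this excludes only finitely many projected directions. Add this line, with $J=\{\pi x\}$.

*Linking task for indices $i\ne j$ and basic sets $B,B'$.* Do nothing unless $\Sigma_i$ and $\Sigma_j$ have been defined and there is an admissible pair $x\in\Sigma_i\cap B$, $y\in\Sigma_j\cap B'$.

In that case, move $x$ slightly along $\Sigma_i$ so that $\pi x$ avoids $N_m$, the zeros of $R_m$, and all existing lines other than $\ell_i$. Then move $y$ slightly along $\Sigma_j$ so that $\pi y$ avoids the zeros of $R_m$, all existing lines other than $\ell_j$, and the lines joining $\pi x$ to points of $N_m$. Each move has to avoid only finitely many points; for the second move this uses $\pi x\notin\ell_j$. The line through $x$ and $y$ now satisfies (α) and (β) with $J=\{\pi x,\pi y\}$. Add it.

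Perform these countably many tasks in a sequence in which each occurs infinitely often. If a point $z$ is marked when $\Lambda_l$ is added, put $\hat z=(z,\varphi_l(z))$. By (I1) and (I2), $\Gamma_m(z)=\hat z$ for all $m\ge l$.

The resulting network has two properties.

* (N1) The points $\hat z$ are dense in $W$. They remain dense after we discard those on finitely many curves $\Sigma_i$, since each $\pi^{-1}(\ell_i)$ is closed and nowhere dense.
* (N2) Let $x\in\Sigma_i\cap W$ and $y\in\Sigma_j\cap W$ be an admissible pair, with $i\ne j$. Arbitrarily close to $x$ and $y$ there are distinct points $x'\in\Sigma_i$ and $y'\in\Sigma_j$ which lie on a common $\Sigma_l$ with $l>s$, and whose projections are marked.

### Step 4. Extension from the network

Put
$$V_m=\{z\in\mathbb D^2:R_m(z)\ne0,\ \|\gamma_m(z)\|<1\}.$$
This open set contains $\overline D\cup N_m$. It also contains all but finitely many points of $O_i$ for each $i\le m$.

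**Claim.** *Suppose $f_m\in H^\infty_1(V_m)$ is given for infinitely many $m$. Then there are $F\in H^\infty_1(U)$ and a subsequence along which*
$$f_m(a_j)\to F(\Gamma(a_j))\quad(j\le k),\qquad f_m(z)\to F(\hat z)\quad(z\text{ marked}).$$

*Proof.* For $i\le m$, the restriction of $f_m$ to $O_i\cap V_m$ extends holomorphically to $O_i$, by Riemann's removable singularity theorem. Pass to a diagonal subsequence that converges locally uniformly on every $O_i$. Regard the limit on $O_i$ as a holomorphic function $g_i$ on $\Sigma_i$. Then $|g_i|\le1$, and $g_i=g_l$ at every point of $\Sigma_i\cap\Sigma_l$ whose projection is marked.

*A continuous extension to $W$.* Fix $x_0\in W$ and a unit vector $v$ such that $x_0+\mathbb Cv$ is admissible. Choose $0<\delta<1$ so that the ball $B(x_0,2\delta)$ lies in $W$, and so that $x+\mathbb Cw$ is admissible whenever $\|x-x_0\|<\delta$ and $\|w-v\|<\delta$.

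If $x\in\Sigma_i$ and $y\in\Sigma_j$ form an admissible pair in $B(x_0,\delta)$, with $i\ne j$, then
$$|g_i(x)-g_j(y)|\le\|x-y\|/\delta.\tag{3.2}$$
To see this, take $x',y'\in B(x_0,\delta)$ and $l$ as in (N2). Every point of the segment $[x',y']$ is the centre of a disc of radius $\delta$ in $\Sigma_l$. Cauchy's estimate gives
$$|g_i(x')-g_j(y')|=|g_l(x')-g_l(y')|\le\|x'-y'\|/\delta.$$
Letting $x'\to x$ and $y'\to y$ proves (3.2).

Now let $x\in\Sigma_i$ and $y\in\Sigma_j$ be arbitrary points of $B(x_0,\delta^2/10)$, allowing $i=j$ or $x=y$. Choose $T$ with
$$2\|x-y\|/\delta<T<2\delta/5.$$
By (N1), there is $u\in\Sigma_l$, with $l\notin\{i,j\}$, such that $\|u-x-Tv\|<T\delta/2$. Then $u\in B(x_0,\delta)$, and both $(u-x)/T$ and $(u-y)/T$ are within distance less than $\delta$ of $v$. So (3.2) applies to $(x,u)$ and to $(y,u)$, giving $|g_i(x)-g_j(y)|\le4T/\delta$. Taking the infimum over $T$, we obtain
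$$|g_i(x)-g_j(y)|\le8\|x-y\|/\delta^2.$$
The $g_i$ therefore define a single function on a dense subset of $W$, which is Lipschitz near every point of $W$. It extends to a continuous function $F$ on $W$ with $|F|\le1$.

*Holomorphy on $W$.* Let $(x,y)$ be any admissible pair in $W$. By (N1) and (N2), it is a limit of pairs $(x_\nu,y_\nu)$, each lying on some $\Sigma_l$ with $l>s$. The functions
$$\zeta\mapsto F\big(x_\nu+\zeta(y_\nu-x_\nu)\big)$$
are holomorphic and bounded by $1$ wherever the argument lies in $U$. By continuity of $F$ and Montel's theorem, $F$ is holomorphic on $\Lambda\cap U$ for every admissible line $\Lambda$.

With $x_0,v,\delta$ as above, let $H$ be any finite-dimensional subspace containing $v$. It has a basis of vectors at distance less than $\delta$ from $v$. In the corresponding coordinates on $x_0+H$, the function $F$ is continuous and separately holomorphic near $x_0$. It is therefore holomorphic there. Since $x_0$ and $H$ are arbitrary, $F$ is holomorphic along every line in $W$. Being continuous, it is holomorphic on $W$.

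*Extension to $U$.* By Hartogs' extension theorem, each $F(\cdot,x)$ extends from $\mathbb D^2\setminus K$ to $\mathbb D^2$. The extension is bounded by $1$, by the maximum principle. For $r<\rho<1$, it is given on $\rho\mathbb D^2$ by the Cauchy integral over the torus $\rho\mathbb T^2$. Hence it is jointly holomorphic, and we obtain $F\in H^\infty_1(U)$.

For marked $z$ we have $f_m(z)\to F(\hat z)$ by construction. For $i\le s$, the functions $g_i\circ\Gamma$ and $F\circ\Gamma$ are holomorphic on the disc $O_i$. They agree near $b$, where $\Gamma$ takes values in $W$. Thus they agree throughout $O_i$, which gives the required convergence at each $a_j$. ∎

### Step 5. Completion of the proof of Proposition 4

Let $\Omega_m$ be the component of $V_m$ containing $\overline D$. We extend functions on $\Omega_m$ by zero to the other components.

*Each marked point lies in $\Omega_m$ for all large $m$.* Suppose a marked point $z$ lies outside $\Omega_m$ for infinitely many $m$. Apply the Claim to the indicator functions of these $\Omega_m$. It gives $F\in H^\infty_1(U)$ with $F(\Gamma(a_1))=1$ and $F(\hat z)=0$, contradicting the maximum principle.

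*Condition (b) holds for $\Omega_m$ for all large $m$.* Otherwise choose counterexamples $f_m$ for infinitely many $m$. By the Claim and Montel's theorem, a subsequence converges locally uniformly on $D$ to a function $f$, and there is $F\in H^\infty_1(U)$ with $f(a_j)=F(\Gamma(a_j))$ for all $j$. By (3.1), $\max_L|f-F\circ\Gamma|<\varepsilon$. The same inequality then holds for late terms of the subsequence, a contradiction.

*Finitely many marked points suffice for (c).* For $y=(z,x)\in Y$, choose $\rho$ with $\max(r,\|z\|)<\rho<1$. Then $|F(y)|$ is at most the maximum of $|F|$ on the compact set $\rho\mathbb T^2\times\{x\}\subset W$. The family $H^\infty_1(U)$ is equicontinuous. By (N1), there is therefore a finite set $N$ of marked points such that
$$|F(y)|\le\max_{w\in N}|F(\hat w)|+\varepsilon\qquad\big(y\in Y,\ F\in H^\infty_1(U)\big).\tag{3.3}$$

Fix $m$ so large that $N\subset N_m\cap\Omega_m$ and (b) holds for $\Omega_m$. For large $\nu$, let $D^{(\nu)}$ be the component containing $\overline D$ of
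$$\{z\in\mathbb C^2:|R_m(z)|>1/\nu,\ \|\Gamma_m(z)\|<1-1/\nu\}.$$
The functions $1/|R_m|$ and $\|\Gamma_m\|$ are continuous and plurisubharmonic on the pseudoconvex set $\{R_m\ne0\}$. Hence $D^{(\nu)}$ is pseudoconvex. Also $(D^{(\nu)},\gamma_m)$ is a stage.

The domains $D^{(\nu)}$ increase to $\Omega_m$, since $\Omega_m$ is path connected. So they eventually contain $N$. They also eventually satisfy (b). Indeed, a sequence of counterexamples would have a subsequential limit in $H^\infty_1(\Omega_m)$, and an $F$ that works for this limit would work for late terms of the subsequence.

Take $D'=D^{(\nu)}$ for large $\nu$, and $\gamma'=\gamma_m$. Condition (a) follows from (I3), and (c) follows from (3.3). ∎

### Step 6. Iteration

Let $(y_j)$ be dense in $U$. Put $D_1=\frac12\mathbb D^2$, $\gamma^1=0$ and $L=\frac14\overline{\mathbb D}^2$. Given stages $(D_j,\gamma^j)$ for $j\le m$, with graph maps $\Gamma^j$, set
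$$d_m=1-\max_{\overline{D_m}}\|\Gamma^m\|>0,\qquad\varepsilon_m=2^{-m-2}\min_{j\le m}d_j.$$
Apply Proposition 4 to $(D_m,\gamma^m)$ with $L$, $Y=\{y_1,\dots,y_m\}$ and $\varepsilon_m$. This gives $(D_{m+1},\gamma^{m+1})$.

The increasing union $\Omega=\bigcup D_m\subset\mathbb D^2$ is a pseudoconvex domain, by the Behnke–Stein theorem. By (a), the maps $\gamma^m$ converge locally uniformly on $\Omega$ to a holomorphic map $\gamma$. Its graph map satisfies
$$\|\Gamma-\Gamma^m\|\le2^{-m-1}d_m\quad\text{on }D_m.$$
Thus $\Gamma(\Omega)\subset U$. The Schwarz lemma on the ball $B(\Gamma^m(z),d_m)\subset U$ gives
$$|F\circ\Gamma-F\circ\Gamma^m|\le2^{-m}\quad\text{on }D_m,\qquad F\in H^\infty_1(U).\tag{3.4}$$

*The map $F\mapsto F\circ\Gamma$ is isometric.* Let $\|F\|=1$. For $j\le m$, (c) and (3.4) give
$$|F(y_j)|\le\|F\circ\Gamma\|+2^{-m-1}+\varepsilon_m.$$
Letting $m\to\infty$ and taking the supremum over $j$ gives $\|F\circ\Gamma\|=1$.

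*It is surjective.* Let $f\in H^\infty_1(\Omega)$. By (b) and (3.4), there are $F_m\in H^\infty_1(U)$ with
$$|f-F_m\circ\Gamma|\le\varepsilon_m+2^{-m}\quad\text{on }L.$$
By Montel's theorem, $H^\infty_1(U)$ is compact for pointwise convergence. A cluster point $F$ of $(F_m)$ satisfies $f=F\circ\Gamma$ on $L$. The identity theorem gives equality on $\Omega$. This proves Theorem C. ∎

## 4. Proof of Theorem B

The idea of the next lemma comes from the work of Cabello Sánchez, Castillo and García [CCG] and of Lassalle and Zalduendo [LZ] on spaces with isomorphic duals.

**Lemma 5.** *If $Z_1$ and $Z_2$ are $C(K)$-spaces with isometric duals, then $H^\infty(B_{Z_1})$ and $H^\infty(B_{Z_2})$ are isometric.*

*Proof.* A bounded multilinear form on a Banach space $Z$ extends to $Z^{**}$ by iterated weak\* limits. This is the Aron–Berner extension [AB]. We use two published facts about it.

* Extending the Taylor series at $0$ term by term defines a linear isometry $H^\infty(B_Z)\to H^\infty(B_{Z^{**}})$ (Davie and Gamelin [DG]).
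* If every operator $Z\to Z^*$ is weakly compact, as holds for $Z=C(K)$, then the extension of every symmetric multilinear form is symmetric and separately weak\* continuous [ACG, §8].

For $Z=C(K)$, the range of this isometry is therefore contained in
$$\{\Phi\in H^\infty(B_{Z^{**}}):d^k\Phi(0)\text{ is separately weak* continuous for every }k\}.$$
Conversely, such a $\Phi$ is the extension of $\Phi|_{B_Z}$, because a separately weak\* continuous multilinear form is determined by its restriction to $Z$. So the range equals the displayed space. That space depends only on the Banach space $Z^*$. ∎

Apply Theorem C with $X=C[0,1]$. Then $\mathbb D^n\times B_X$ is the unit ball of $Z_1=C(K)$, where $K$ is the disjoint union of $[0,1]$ and $n$ points. We obtain a bounded pseudoconvex domain $\Omega\subset\mathbb C^n$ with $H^\infty(\Omega)$ isometric to $H^\infty(B_{Z_1})$.

Let $K'$ be the one-point compactification of a discrete set of cardinality continuum, and let $Z_2=C(K\sqcup K')$. This space is nonseparable. Write $M_c(K)$ for the space of atomless measures on $K$. Every Radon measure on $K'$ is atomic, and $K$ has cardinality continuum. Hence, isometrically,
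$$Z_2^*=M_c(K)\oplus_1\ell^1(K\sqcup K')\cong M_c(K)\oplus_1\ell^1(K)=Z_1^*.$$

By Lemma 5, both $G^\infty(\Omega)$ and $G^\infty(B_{Z_2})$ have dual isometric to $H^\infty(\Omega)$. The first is separable, because $z\mapsto\delta_z$ is norm continuous on $\Omega$. The second is nonseparable, because testing on linear functionals gives $\|\delta_x-\delta_y\|\ge\|x-y\|$ for $x,y\in B_{Z_2}$. This proves Theorem B. ∎

## 5. A further consequence

**Corollary 6.** *For every separable Banach space $X$, there is a bounded pseudoconvex domain $\Omega\subset\mathbb C^2$ such that $X^*$ is isometric to a $1$-complemented subspace of $H^\infty(\Omega)$. In particular, for some such $\Omega$, the space $H^\infty(\Omega)$ fails the approximation property, the Dunford–Pettis property and the Grothendieck property.*

*Proof.* Taking the derivative at the origin in the $X$-variable is a contractive projection of $H^\infty(\mathbb D^2\times B_X)$ onto $X^*$. Theorem C gives the first assertion.

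For the second, take $X=X_0\oplus\ell^2\oplus c_0$, where $X_0$ is separable, reflexive and fails the approximation property [En]. The summands $X_0^*$, $\ell^2$ and $\ell^1$ of $X^*$ fail the three properties respectively. Each property passes to complemented subspaces. ∎

By contrast, Bourgain proved that $H^\infty(\mathbb D)$ has the Dunford–Pettis and Grothendieck properties [B1, B2]. The corollary says nothing about the approximation property of $H^\infty(\mathbb D)$.
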